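\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Proj}{\mathrm{Proj}\,}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\length}{\mathrm{length}}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}

\title[Valuation rings and embedding dimension]
{Valuation rings in characteristic $p$\\ and\\ their models of small embedding dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

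\begin{abstract}
Let $F$ be a function field of dimension $d$ over an algebraically closed field of characteristic $p>0$. Local uniformization predicts that a valuation ring $V$ of $F$ is a filtered union of algebraic local rings of embedding dimension at most $d$. We prove this with $3d$ in place of $d$, for all $p$, all $d$ and all $V$. We deduce that $V=R/J$, where $R$ is a direct limit of regular local rings of dimension at most $3d$ and $J=J^2$. We also show that every projective model of $F$ has a modification of embedding dimension less than $2^d$ which satisfies the lifting criterion for smoothness up to any prescribed order. The main tool is a bound, in terms of $p$, the dimension and the multiplicity, for the power of Frobenius which carries a local ring into its generic projection to $2d$-space.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $k$ be an algebraically closed field, let $F$ be a finitely generated extension of $k$ of transcendence degree $d\geq 1$, and let $V\supset k$ be a valuation ring of $F$. For $f_1,\dots,f_n\in V$ write $k[f_1,\dots,f_n]_V$ for the localization of $k[f_1,\dots,f_n]$ at the center of $V$. In characteristic zero, Zariski's local uniformization theorem \cite{Za} gives
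\begin{equation}\label{intro:LU}
V=\bigcup_\lambda B_\lambda \qquad \text{(filtered union)},
\end{equation}
where the $B_\lambda$ are regular rings of this form. In particular they have embedding dimension at most $d$. In characteristic $p$ the same statement is a central open problem as soon as $d\geq 4$.

One can always write $V$ as a filtered union of possibly singular rings $k[f_1,\dots,f_n]_V$, but a priori their embedding dimension tends to infinity. Here we ask whether it can be kept bounded, and how close to $d$ the bound can be. The answer is given by the following result.

\begin{thm}\label{intro:main}
Let $k$ be algebraically closed of characteristic $p>0$, and let $F$, $d$ and $V$ be as above.

(a) Every finite subset of $V$ is contained in $k[f_1,\dots,f_{3d}]_V$ for suitable $f_1,\dots,f_{3d}\in V$. Hence $V$ is a filtered union of local rings essentially of finite type over $k$ of embedding dimension at most $3d$.

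(b) There are local $k$-homomorphisms $R_1\to R_2\to\cdots$ between localizations of $k[X_1,\dots,X_{3d}]$ at prime ideals, and an ideal $J$ of $R=\varinjlim R_n$, such that
\[ V\cong R/J \qquad\text{and}\qquad J=J^{[p]}=J^2 .\]
Moreover $V\otimes^{\LL}_R V\cong V$, and the cotangent complex $\LL_{V/R}$ vanishes.

(c) Let $X$ be a projective model of $F$ and let $N\geq1$. There is a projective birational morphism $g:Y\to X$ with the following two properties at every closed point $y$ of $Y$. The ring $\cO_{Y,y}$ has embedding dimension at most $2^d-1$. For every presentation $\cO_{Y,y}=P/I$ as a quotient of a $k$-algebra $P$, the map $\cO_{X,g(y)}\to P/I$ lifts to $P/I^N$.
\end{thm}

This theorem falls short of local uniformization. The latter would replace the bound $3d$ on the embedding dimension in (a) by $d$, which is the smallest conceivable value, and it would make $V$ itself a filtered colimit of regular rings, with no ideal $J$. We prove neither. What Theorem \ref{intro:main} settles is that a bound exists, that it is independent of the characteristic, of the field and of the valuation, and that its optimal order of growth is linear in $d$.

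The known cases of local uniformization in characteristic $p$ carry a restriction. Cossart and Piltant \cite{CP} treat $d\leq3$. Knaf and Kuhlmann \cite{KK} treat Abhyankar valuations. Resolution in large characteristic is the subject of a recent note of Perry and Schreieder \cite{PS}. Temkin \cite{Te} uniformizes every valuation after a purely inseparable extension of $F$, and it follows that perfect valuation rings are filtered colimits of smooth algebras, see \cite{AD}. Approaches to the general problem continue to be proposed, for instance in \cite{Ti}; we know of none that has been confirmed.

Two lines of work allow singular models and keep the field $F$. Popescu studies valuation rings as limits of complete intersections, see \cite{Po}. The projection method of Albanese \cite{Al}, developed by Artin and Abhyankar, produces a projective model of $F$ all of whose points have multiplicity at most $d!$, see \cite{Ab} and \cite{Ko} Chapter 2. A bound on the multiplicity does not bound the embedding dimension of a ring which is not Cohen--Macaulay. To our knowledge, no linear or polynomial bound on the embedding dimension, valid for all $p$ and all valuations, has appeared before.

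The proof of (a) rests on the observation that \emph{the generic projection of a singularity to $\bA^{2d}$ loses only a bounded power of Frobenius}. More precisely, if $\cO$ is the local ring of a closed point on a variety of dimension $d$ and $C\subset\cO$ is the local ring of its generic projection, then
\begin{equation}\label{intro:frob}
\cO^q\subset C
\end{equation}
for a power $q$ of $p$ which depends only on $p$, $d$ and the multiplicity of $\cO$. On the other hand, for any $q$, a finite subset $A$ of $V$ satisfies
\begin{equation}\label{intro:T}
A\subset V^q[T_1,\dots,T_d]
\end{equation}
for suitable $T_i\in V$. The coefficients in (\ref{intro:T}) depend on $q$. But Albanese's method places them in a local ring of multiplicity at most $d!$, so that $q$ can be fixed in advance. The $2d$ generators of $C$ and the $d$ elements $T_i$ then account for the number $3d$.

The sections run as follows. In Section 1 we adapt Albanese's method so that the model obtained dominates a given one. In Section 2 we prove (\ref{intro:frob}), using two theorems of Hochster and Huneke on absolute integral closures. Section 3 is devoted to (\ref{intro:T}). In Section 4 these results are combined to give part (a). Section 5 contains an elementary lifting lemma, from which we derive parts (b) and (c) in Section 6.

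\section*{Notation}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $F/k$ is finitely generated of transcendence degree $d\geq 1$. Thus $[F:F^p]=p^d$. Varieties are integral. A \textbf{projective model} of $F$ is a projective variety over $k$ with function field $F$.

The letters $q$ and $Q$ denote powers $p^e$ with $e\geq1$. If $B$ is a ring of characteristic $p$, then $B^q$ is its subring of $q$-th powers. If $I$ is an ideal, then $I^{[q]}$ is the ideal generated by the $q$-th powers of its elements. We use multi-index notation $z^\nu=z_1^{\nu_1}\cdots z_r^{\nu_r}$ and $|\nu|=\sum\nu_i$, and $\nu<q$ means that $0\leq\nu_i<q$ for all $i$.

A \textbf{valuation ring of $F$} is always assumed to contain $k$. Its rank is at most $d$. We call it \textbf{rational} if its residue field is $k$. The extension theorem for places gives two facts:
\begin{itemize}
\item every local $k$-subalgebra of $F$ with residue field $k$ is dominated by a rational valuation ring of $F$;
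\item every valuation ring of $F$ is a localization of a rational one.
\end{itemize}

We also use the valuative criterion for integral dependence (\cite{HS} \S6.8): an element of a domain $D$ is integral over an ideal $\fa$ if and only if it lies in $\fa U$ for every valuation ring $U\supset D$ of the fraction field. If $D$ is local, it is enough to test those $U$ which dominate $D$, since every other $U$ contains one of them.

If $H$ and $H'$ are $k$-subspaces of $F$, then $HH'$ is the span of the products $hh'$. We write $H^{(m)}$ for the product of $m$ copies of $H$.

\section{The projective models attached to linear systems}

The method of this section is that of Albanese \cite{Al}, \cite{Ab}: one projects repeatedly from bad points and counts. We add one count which ensures domination of a given model, and one which controls the embedding dimension.

Let $H\neq0$ be a finite-dimensional $k$-subspace of $F$. Put
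\[ Y_H=\Proj \bigoplus_{m\geq0}H^{(m)},\qquad \deg H=\lim_{m\to\infty}\frac{d!\,\dim H^{(m)}}{m^d}, \]
and put $\deg 0=0$. The projective variety $Y_H$ is covered by the open sets $\Spec k[H/s]$ with $0\neq s\in H$. Its function field is a subfield of $F$, so the limit exists and is finite. Every projective model of $F$ has the form $Y_H$.

\begin{defn}
Let $V$ be a rational valuation ring of $F$, and let $s\in H$ have minimal value. We set
\[ H_V=\{h\in H \mid h/s\in\fm_V\},\qquad \cO_{H,V}=k[H/s]_V .\]
\end{defn}

Since $V$ is rational, $H=ks\oplus H_V$. The maximal ideal of $\cO_{H,V}$ is generated by $H_V/s$. The local ring of any closed point of $Y_H$ is equal to $\cO_{H,V}$, where $V$ is any rational valuation ring which dominates it.

\begin{lem}\label{lem:drop}
Write $(\cO,\fm)$ for the local ring $\cO_{H,V}$. Let $W\neq0$ be a finite-dimensional subspace of $F$.
\begin{enumerate}
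\item For $m\geq1$ we have $\dim H^{(m)}-\dim H_V^{(m)}\geq\length(\cO/\fm^m)$. In particular, if $\dim\cO=d$, then $\deg H-\deg H_V$ is at least the multiplicity of $\cO$.
\item We have $\dim WH-\dim WH_V\geq1$. If equality holds, then $W/w\subset\cO$ for some non-zero $w\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Division by $s^m$ defines a linear map $H^{(m)}\to\cO/\fm^m$ which kills $H_V^{(m)}$. Its image contains all products of fewer than $m$ elements of $H_V/s$, so it is surjective. For the second assertion, multiply by $d!/m^d$ and let $m$ tend to infinity.

(2) Let $M=W\cO\subset F$. This is a non-zero finitely generated $\cO$-module. Division by $s$ defines a linear map $WH\to M/\fm M$ which kills $WH_V$. It is surjective because $W$ spans $M/\fm M$. By Nakayama's lemma $M/\fm M\neq0$. If this space has dimension one, then $M=w\cO$ for some $w\in W$.
\end{proof}

\begin{prop}\label{prop:albanese}
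Let $X$ be a projective model of $F$.
\begin{enumerate}
\item There is a projective birational morphism $Y\to X$ such that every closed point of $Y$ has multiplicity at most $d!$.
\item There is a projective birational morphism $Y\to X$ such that every closed point of $Y$ has embedding dimension at most $2^d-1$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $X=Y_W$ and put $h(n)=\dim W^{(n)}$. Then $h(n)=cn^d+O(n^{d-1})$ with $c>0$, and $\deg W^{(n)}=d!\,c\,n^d$.

(1) Let $H\neq 0$ and let $V$ be rational. Say that $V$ is \emph{bad of the first kind} for $H$ if $\dim WH-\dim WH_V\geq2$. If this is not the case, $\cO_{H,V}$ contains some $k[W/w]$ by Lemma \ref{lem:drop} (2), so it has fraction field $F$ and dimension $d$. We then say that $V$ is \emph{bad of the second kind} if the multiplicity of $\cO_{H,V}$ is at least $d!+1$.

Suppose that no $V$ is bad for $H$. Then $Y_H$ is a model of $F$. The rational map $Y_H\dashrightarrow X$ is defined at every closed point, since each local ring contains an affine chart of $X$. So $Y=Y_H$ has the required property.

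Suppose on the contrary that every $H\neq0$ has a bad valuation ring. Start from $W^{(n)}$ and repeatedly replace $H$ by $H_V$ with $V$ bad. We reach $0$ after $h(n)$ steps. Let $N_1$ and $N_2$ be the numbers of steps of the first and second kind. The integer $\dim WH$ starts at $h(n+1)$. It drops by at least one at every step, and by at least two at steps of the first kind. The number $\deg H$ never increases, and it drops by at least $d!+1$ at steps of the second kind. Therefore
\[ h(n)=N_1+N_2\leq \big(h(n+1)-h(n)\big)+\frac{d!}{d!+1}\,c\,n^d , \]
which is false for large $n$.

(2) Argue in the same way, but call $V$ bad of the second kind if the embedding dimension of $\cO_{H,V}$ is at least $2^d$. By Lemma \ref{lem:drop} (1) with $m=2$, such a step lowers $\dim H^{(2)}$ by at least $2^d+1$. We obtain
\[ h(n)\leq\big(h(n+1)-h(n)\big)+\frac{h(2n)}{2^d+1}, \]
which is again false for large $n$.
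\end{proof}

\section{Frobenius powers and generic projections}

A generic linear projection to a space of sufficiently large dimension preserves distances between points. This is the starting point of the theory of Lipschitz saturation of Pham and Teissier \cite{PT}; for the algebraic formulation see Lipman \cite{Li}. We show that in characteristic $p$ a bounded Frobenius power of a Lipschitz function is regular.

For a domain $D$, denote by $D^+$ its integral closure in an algebraic closure of its fraction field. Let $S=k[[x_1,\dots,x_d]]$, let $K$ be its fraction field, and let $\overline K\supset S^+$ be an algebraic closure. We use the following results of Hochster and Huneke.

\begin{thm}\label{thm:HH}
\leavevmode
\begin{enumerate}
\item The ring $S^+$ is faithfully flat over $S$ \emph{(\cite{HH92} Theorem 5.15 and \S6.7)}.
\item Let $D$ be a noetherian domain of characteristic $p$, and let $\fa$ be an ideal generated by $m$ elements. Then the integral closure of $\fa^m$ is contained in $\fa D^+$ \emph{(\cite{HH95} Theorem 7.1)}.
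\end{enumerate}
\end{thm}

We begin with an interpolation lemma.

\begin{lem}\label{lem:interp}
Let $D$ be a ring of characteristic $p$. Let $\lambda_1,\dots,\lambda_r$ be $m$-tuples of elements of $D$, and let $\fa_{ij}$ be the ideal generated by the coordinates of $\lambda_i-\lambda_j$. Let $\beta_1,\dots,\beta_r\in D$ satisfy $\beta_i-\beta_j\in\fa_{ij}$ for all $i,j$. If $Q\geq r$, there is a polynomial $P\in D[Z_1,\dots,Z_m]$ with
\[ P(\lambda_i)=\beta_i^{Q^{r-1}}\qquad (i=1,\dots,r). \]
\end{lem}

\begin{proof}
For $n=1,\dots,r$ we construct $P_n$ with $P_n(\lambda_i)=\beta_i^{Q^{n-1}}$ for $i\leq n$. Take $P_1=\beta_1$. Given $P_n$ with $n<r$, put
\[ \varepsilon=\beta_{n+1}^{Q^{n-1}}-P_n(\lambda_{n+1}). \]
Let $i\leq n$. Modulo $\fa_{i,n+1}$ we have $\lambda_{n+1}\equiv\lambda_i$ and $\beta_{n+1}\equiv\beta_i$, so $\varepsilon\in\fa_{i,n+1}$. Hence there is a polynomial $L_i$ of degree at most one with $L_i(\lambda_i)=0$ and $L_i(\lambda_{n+1})=\varepsilon$. Set
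\[ P_{n+1}=P_n^Q+\varepsilon^{Q-n}L_1\cdots L_n .\]
For $i\leq n$ its value at $\lambda_i$ is $\beta_i^{Q^n}$. Its value at $\lambda_{n+1}$ is $P_n(\lambda_{n+1})^Q+\varepsilon^Q=\beta_{n+1}^{Q^n}$.
\end{proof}

\begin{prop}\label{prop:lipschitz}
Let $B$ be a finite torsion-free $S$-algebra of rank $\mu\geq1$, and let $b,\ell_1,\dots,\ell_m\in B$. Assume that
\begin{equation}\label{eq:lip}
\sigma(b)-\tau(b)\in\sum_{i=1}^m\big(\sigma(\ell_i)-\tau(\ell_i)\big)U
\end{equation}
for all $S$-algebra homomorphisms $\sigma,\tau:B\to\overline K$ and all valuation rings $U$ of $\overline K$ dominating $S$. If $Q\geq\max(m,\mu)$, then
\[ b^{Q^{\mu+1}}\in S[\ell_1,\dots,\ell_m]. \]
\end{prop}

\begin{proof}
Let $\sigma_1,\dots,\sigma_r$ be the $S$-algebra homomorphisms $B\to\overline K$. We have $1\leq r\leq\mu$. Their images generate a finite $S$-algebra $D\subset S^+$. It is a local domain because $S$ is complete, and $D^+=S^+$. Put $\lambda_i=(\sigma_i(\ell_1),\dots,\sigma_i(\ell_m))$ and define $\fa_{ij}\subset D$ as in Lemma \ref{lem:interp}.

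Every valuation of the fraction field of $D$ extends to $\overline K$. So (\ref{eq:lip}) and the valuative criterion show that $\sigma_i(b)-\sigma_j(b)$ is integral over $\fa_{ij}$. Its $m$-th power is then integral over $\fa_{ij}^m$, and lies in $\fa_{ij}S^+$ by Theorem \ref{thm:HH} (2). Since $Q\geq m$, the elements $\beta_i=\sigma_i(b)^Q$ satisfy the hypothesis of Lemma \ref{lem:interp} in the ring $S^+$. We obtain $P\in S^+[Z_1,\dots,Z_m]$ with $P(\lambda_i)=\sigma_i(b)^{Q^r}$ for all $i$.

Consider the element
\[ \xi=b^{Q^r}\otimes1-P(\ell_1\otimes1,\dots,\ell_m\otimes1)\ \in\ B\otimes_SS^+ .\]
As $B$ is torsion-free and $S^+$ is flat, $B\otimes_SS^+$ is a subring of $B\otimes_S\overline K$, a $\overline K$-algebra of dimension $\mu$. Every $\overline K$-algebra homomorphism $B\otimes_S\overline K\to\overline K$ kills $\xi$. So $\xi$ is nilpotent, and $\xi^Q=0$ because $Q\geq\mu$. This says that
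\[ b^{Q^{r+1}}\otimes 1=P(\ell_1\otimes1,\dots,\ell_m\otimes1)^Q .\]
Let $M$ be the $S$-module $B/S[\ell_1,\dots,\ell_m]$. The class of $b^{Q^{r+1}}$ vanishes in $M\otimes_SS^+$, hence in $M$ by faithful flatness. Since $r\leq\mu$, the proposition follows.
\end{proof}

\begin{thm}\label{thm:projection}
Let $(\cO,\fm)$ be the local ring of a closed point of a variety of dimension $d$ over $k$, and let $\mu$ be its multiplicity. There are $\ell_1,\dots,\ell_{2d}\in\fm$ with the following property. If $C$ is the localization of $k[\ell_1,\dots,\ell_{2d}]\subset\cO$ at its intersection with $\fm$, then
\[ \cO^q\subset C\qquad\text{for } q=Q^{\mu+1},\quad Q\geq\max(2d,\mu). \]
\end{thm}

\begin{proof}
I) \emph{Choice of the projection.} Write $\cO=\cO_{Y,0}$, where $Y\subset\bA^M$ is a closed subvariety through the origin. Let $z=(z_1,\dots,z_M)$ be the coordinates. Let
\[ \Gamma\subset Y\times Y\times\PP^{M-1} \]
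be the closure of the graph of the map $(\alpha,\beta)\mapsto[\alpha-\beta]$, which is defined off the diagonal. It is irreducible of dimension $2d$. Its fibre $\Gamma_0\subset\PP^{M-1}$ over $(0,0)$ is a proper closed subset of $\Gamma$, so $\dim\Gamma_0\leq2d-1$. General linear forms $\ell_1,\dots,\ell_{2d}$ in $z$ therefore satisfy:
\begin{itemize}
\item[(i)] they have no common zero on $\Gamma_0$;
\item[(ii)] the morphism $\ell:Y\to\bA^{2d}$ is finite;
\item[(iii)] the origin is the only point of $\ell^{-1}(0)$.
\end{itemize}
Indeed, the first $d$ forms already define a finite morphism, and a general $\ell_{d+1}$ does not vanish at the finitely many other points of their zero set in $Y$.

II) \emph{The Lipschitz condition.} Let $U\supset k$ be a valuation ring and let $\alpha,\beta:\cO\to U$ be local $k$-homomorphisms. We claim that
\begin{equation}\label{eq:lip2}
\alpha(z_j)-\beta(z_j)\in\sum_{i=1}^{2d}\big(\alpha(\ell_i)-\beta(\ell_i)\big)U\qquad(j=1,\dots,M).
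\end{equation}
We may assume that $\alpha(z)\neq\beta(z)$. Write $\alpha(z)-\beta(z)=\delta u$, where $\delta\in U$ and $u$ is an $M$-tuple in $U$ with a unit coordinate. Then $(\alpha,\beta,[u])$ is a $U$-point of $Y\times Y\times\PP^{M-1}$. It sends the generic point of $\Spec U$ into $\Gamma$, hence it sends the closed point into $\Gamma_0$. By (i), some $\ell_i(u)$ is a unit. For this $i$ the element $\alpha(\ell_i)-\beta(\ell_i)=\delta\,\ell_i(u)$ generates $\delta U$, which proves (\ref{eq:lip2}).

III) \emph{A Noether normalization of degree $\mu$.} Take for $\beta$ the composite $\cO\to k\to U$. Then (\ref{eq:lip2}) shows that $\fm$ is integral over the ideal $(\ell_1,\dots,\ell_{2d})$. Since $k$ is infinite, $d$ general $k$-linear combinations $x_1,\dots,x_d$ of the $\ell_i$ generate a reduction of $\fm$ (\cite{HS} Chapter 8). The completion $B=\widehat{\cO}$ is thus a finite extension of $S=k[[x_1,\dots,x_d]]$. It is reduced and equidimensional because $\cO$ is an excellent domain. So it is torsion-free over $S$. Its rank is the multiplicity of the ideal $(x_1,\dots,x_d)$, which is $\mu$ (\cite{Ma} Theorems 14.8 and 14.13).

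If $U$ is a valuation ring of $\overline K$ dominating $S$, every $S$-algebra homomorphism $B\to\overline K$ takes values in $U$ and is local. So by (\ref{eq:lip2}) we can apply Proposition \ref{prop:lipschitz} to $b=z_j$. It gives
\[ z_j^q\in S[\ell_1,\dots,\ell_{2d}]\subset\widehat{\cO}\qquad (j=1,\dots,M).\]

IV) \emph{Descent from the completion.} By (ii) and (iii), $\cO$ is finite over $C$. Hence $\widehat\cO=\cO\otimes_C\widehat C$, and the map $\cO/C\to\widehat\cO/\widehat C$ is injective. The ring $\widehat C$ contains $S[\ell_1,\dots,\ell_{2d}]$. Therefore $z_j^q\in C$ for all $j$, and so $f^q\in C$ for every regular function $f$ on $Y$. If $f(0)\neq0$, then $f^q$ is a unit of $C$. This proves $\cO^q\subset C$.
\end{proof}

\section{Description of a valuation ring in terms of its $q$-th powers}

In this section $L$ is any field of characteristic $p$ with $[L:L^p]=p^n<\infty$. Recall that a $p$-basis of $L$ is a family $T=(T_1,\dots,T_n)$ with $L=L^p(T)$. The monomials $T^\nu$ with $\nu<q$ then form a basis of $L$ over $L^q$.

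For $q=p$, a result of the following kind is due to Gabber, see the appendix of \cite{KST}. The estimate for extensions of degree $p$ used below is of a type familiar from \cite{GR} Chapter 6. Iterating the case $q=p$ would introduce $n$ new generators at each stage. We need the number of generators to be independent of $q$.

\begin{prop}\label{prop:T}
Let $V$ be a valuation ring of finite rank with fraction field $L$, let $A\subset V$ be finite, and let $q$ be a power of $p$. There is a $p$-basis $T_1,\dots,T_n$ of $L$ contained in $V$ such that $A\subset V^q[T_1,\dots,T_n]$.
\end{prop}

We treat rank one first. Let $U$ be a valuation ring of rank one with fraction field $L$, absolute value $|\cdot|$ and residue field $\kappa$.

\begin{defn}
Let $0<\theta\leq1$. A family $z=(z_1,\dots,z_r)$ in $U$ is \textbf{$(q,\theta)$-orthogonal} if
\[ \Big|\sum_{\nu<q}c_\nu^q z^\nu\Big|\geq\theta\,\max_\nu|c_\nu|^q\qquad\text{for all } c_\nu\in L .\]
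\end{defn}

A $(p,\theta)$-orthogonal family is $p$-independent. A lift of a $p$-independent family of $\kappa$ is $(p,1)$-orthogonal. In particular $[\kappa:\kappa^p]=p^f$ with $f\leq n$.

\begin{lem}\label{lem:orth}
Let $t=(t_1,\dots,t_f)$ be a lift to $U$ of a $p$-basis of $\kappa$, and let $0<\theta<1$. Then $t$ extends to a $p$-independent family $z=(t,u_1,\dots,u_s)$ in $U$ such that, for every $q$, the family $z$ is $(q,\theta^{q-1})$-orthogonal and the field $L^q(z)$ is dense in $L$.
\end{lem}

\begin{proof}
I) We first find a $(p,\theta)$-orthogonal family $z$ extending $t$ with $L^p(z)$ dense.

If the valuation is discrete, let $z=(t,u_1)$ with $u_1$ a uniformizer. This family is $(p,1)$-orthogonal. The field $L^p(z)$ has the same value group and residue field as $L$, so it is dense.

Suppose that the valuation is not discrete. Choose $0<\rho<1$ with $\rho^{(p-1)n}\geq\theta$, and put $L_0=L^p(t)$. Assume that $L_{i-1}$ has been defined and is not dense in $L$. Pick $y\in L$ at distance $\delta>0$ from $L_{i-1}$. The value group of $L_0$ is dense, so there is $r\in L_0$ with $\delta<|r|\leq\delta/\rho$. Choose $c\in L_{i-1}$ with $|y-c|\leq|r|$, and put
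\[ u_i=(y-c)/r,\qquad L_i=L_{i-1}(u_i). \]
Then $u_i\in U$, and its distance from $L_{i-1}$ is at least $\rho$. Since $[L_i:L_{i-1}]=p$, we reach a dense subfield $L_s$ with $s\leq n-f$.

Let $g\in L_{i-1}[Z]$ have degree less than $p$, and let $\|g\|$ be the maximum of the absolute values of its coefficients. We claim that
\begin{equation}\label{eq:gauss}
|g(u_i)|\geq\rho^{p-1}\|g\| .
\end{equation}
Let $E$ be the completion of $L_{i-1}$, and work in an algebraic closure $\overline E$. It contains $u_i$, because $u_i^p\in E$. We may assume $g\neq0$. A root $\alpha$ of $g$ has degree less than $p$ over $E$. So it is separable, and the average of its conjugates is defined and lies in $E$. The $E$-automorphisms of $\overline E$ are isometries and fix $u_i$. Hence all conjugates of $\alpha$ have the same distance from $u_i$, and their average is at least as close to $u_i$. It follows that $|u_i-\alpha|\geq\rho$. As $|u_i|\leq1$, we get $|u_i-\alpha|\geq\rho\max(1,|\alpha|)$. Taking the product over the roots and using Gauss's lemma gives (\ref{eq:gauss}).

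By (\ref{eq:gauss}) and induction on $i$, the family $(t,u_1,\dots,u_i)$ is $(p,\rho^{(p-1)i})$-orthogonal. So $z=(t,u_1,\dots,u_s)$ is $(p,\theta)$-orthogonal.

II) The conclusion of the lemma now holds for $q=p$. Assume that it holds for $q$, and write
\[ \sum_{\nu<pq}c_\nu^{pq}z^\nu=\sum_{\nu'<p}\Big(\sum_{\nu''<q}c_{\nu'+p\nu''}^{\,q}\,z^{\nu''}\Big)^p z^{\nu'} .\]
The absolute value of this sum is at least $\theta\cdot\theta^{p(q-1)}\max|c_\nu|^{pq}$, and $\theta^{1+p(q-1)}\geq\theta^{pq-1}$. The same formula shows that $L^{pq}(z)$ is dense in $L^p(z)$, hence in $L$.
\end{proof}

\begin{lem}\label{lem:rankone}
Let $t$ be as in Lemma \ref{lem:orth} and let $A\subset\fm_U$ be finite. There are $T_1,\dots,T_{n-f}\in\fm_U$ with $A\subset U^q[t,T_1,\dots,T_{n-f}]$.
\end{lem}

\begin{proof}
Choose $0<\theta<1$ such that $\eta=\theta^{q-1}$ satisfies $\eta\geq|a|$ for all $a\in A$. Let $z=(t,u)$ be given by Lemma \ref{lem:orth}, and put $E=L^q(z)$. By orthogonality,
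\begin{equation}\label{eq:conductor}
\{e\in E\mid |e|\leq\eta\}\subset U^q[z].
\end{equation}
Complete $z$ to a $p$-basis $(z,y)$ of $L$, where $y$ has $n-f-s$ entries. Then $L=E[y]$. For $a\in A$ choose a polynomial $P_a$ over $E$ with $a=P_a(y)$.

Let $c\in U$ be non-zero. Since $E$ is dense, we can write $y=\gamma+c^qy'$, where the entries of $\gamma$ lie in $E$ and those of $y'$ lie in $U$. Expanding $P_a(\gamma+c^qy')$ gives
\[ a=P_a(\gamma)+\sum_{\nu\neq0}e_{a,\nu}\,y'^{\,\nu},\qquad e_{a,\nu}=c^{q|\nu|}\,(\partial^{[\nu]}P_a)(\gamma)\in E, \]
where $\partial^{[\nu]}$ denotes the Hasse derivative. The entries of $\gamma$ are bounded independently of $c$. So for $|c|$ small enough we have $|e_{a,\nu}|\leq\eta$ for all $a$ and all $\nu\neq0$. Then $|P_a(\gamma)|\leq\eta$ as well. By (\ref{eq:conductor}) we obtain $A\subset U^q[t,u,y']$.

The family $(u,y')$ has $n-f$ entries. The ring $U^q[t]$ maps onto $\kappa$. Subtracting suitable elements of $U^q[t]$ from these entries moves them into $\fm_U$ and does not change the ring $U^q[t,u,y']$.
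\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:T}]
Enlarge $A$ so that it contains a $p$-basis of $L$. Any $n$ elements $T_i$ with $A\subset V^q[T]$ then satisfy $L=L^p(T)$, and so form a $p$-basis. It is therefore enough to find such elements in $V$.

We use induction on the rank. In rank zero $V=L$, and any $p$-basis will do. Otherwise let $\fp$ be the prime of height one of $V$. Then $U=V_\fp$ has rank one and $\fm_U=\fp$. The ring $V/\fp$ is a valuation ring of smaller rank, and its fraction field is the residue field $\kappa$ of $U$. By induction there is a lift $t$ to $V$ of a $p$-basis of $\kappa$ such that $A\subset V^q[t]+\fp$. Subtracting elements of $V^q[t]$, we obtain a finite set $A'\subset\fp$ with $A\subset V^q[t]+A'$.

By Lemma \ref{lem:rankone} there is a family $T$ of $n-f$ elements of $\fp$ such that each $a\in A'$ is a finite sum
\[ a=\sum_{\pi<q}\ \sum_{\nu}c_{a,\pi,\nu}^{\,q}\;t^\pi T^\nu\qquad\text{with } c_{a,\pi,\nu}\in U .\]
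Reduce this relation modulo $\fp$. The residues of the monomials $t^\pi$ are linearly independent over $\kappa^q$, so $c_{a,\pi,0}\in\fp\subset V$. Choose $w\in V\setminus\fp$ such that all $w\,c_{a,\pi,\nu}$ lie in $V$, and put $T'=T/w^q$. The entries of $T'$ still lie in $\fp$. For $\nu\neq0$ we have
\[ c_{a,\pi,\nu}^{\,q}\,T^\nu=\big(w^{|\nu|}c_{a,\pi,\nu}\big)^q\,T'^{\,\nu}\in V^q[T'] .\]
Hence $A\subset V^q[t,T']$, and the family $(t,T')$ has $n$ entries.
\end{proof}

\section{Proof of Theorem 0.1 (\textbf{a})}

Let $A\subset V$ be finite. We first reduce to the rational case. Write $V=V'_\fp$ with $V'$ rational, and write the elements of $A$ as fractions $a/b$ with $a\in V'$ and $b\in V'\setminus\fp$. If all the numerators and denominators lie in $k[f_1,\dots,f_{3d}]_{V'}$, then $A\subset k[f_1,\dots,f_{3d}]_V$. So we may assume that $V$ is rational.

Fix a power $Q$ of $p$ with $Q\geq\max(2d,d!)$, and put
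\[ q=Q^{\,d!+1}. \]
This number depends only on $p$ and $d$. By Proposition \ref{prop:T} there are $T_1,\dots,T_d\in V$ and a finite set $A_1\subset V$ such that
\begin{equation}\label{eq:A1}
A\subset k[A_1]^q[T_1,\dots,T_d].
\end{equation}
Enlarge $A_1$ inside $V$ so that it generates the field $F$. Let $W$ be the span of $1$ and $A_1$. Then $X=Y_W$ is a projective model of $F$, and its local ring at the center of $V$ is $k[A_1]_V$.

Let $Y\to X$ be given by Proposition \ref{prop:albanese} (1). As $V$ is rational, its center on $Y$ is a closed point. The local ring $\cO$ of this point contains $A_1$, is dominated by $V$, and has multiplicity at most $d!$. By Theorem \ref{thm:projection} there are $\ell_1,\dots,\ell_{2d}\in\cO$ with
\[ k[A_1]^q\subset\cO^q\subset k[\ell_1,\dots,\ell_{2d}]_V .\]
Together with (\ref{eq:A1}) this gives
\[ A\subset k[\ell_1,\dots,\ell_{2d},T_1,\dots,T_d]_V ,\]
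which is the first assertion of (a). It implies that the rings $k[f_1,\dots,f_{3d}]_V$ form a filtered family with union $V$. Each of them is a quotient of a regular local ring of dimension at most $3d$, whence the second assertion. \qed

\begin{rem}
A finite set generates a finitely generated field. So part (a) holds for the valuation rings of any extension of $k$ of transcendence degree $d$, finitely generated or not. It applies for instance to every strictly henselian valuation ring of transcendence degree $d$ over $\mathbb{F}_p$, since such a ring contains $\overline{\mathbb{F}}_p$.
\end{rem}

\section{Liftings to Frobenius neighbourhoods}

\begin{lem}\label{lem:lift}
Let $T=(T_1,\dots,T_d)$ be a $p$-basis of $F$, and let $B\subset F$ be a $k$-subalgebra containing $T$.
\begin{enumerate}
\item An element of $B^q[T]$ which is invertible in $B$ is invertible in $B^q[T]$.
\item If $B=P/I$ for a $k$-algebra $P$, the inclusion $B^q[T]\to B$ lifts to a $k$-algebra homomorphism $B^q[T]\to P/I^{[q]}$.
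\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $b^{-1}=b^{q-1}(b^{-1})^q$.

(2) For $b\in B$ choose a lift $\tilde b\in P$. The class of $\tilde b^{\,q}$ modulo $I^{[q]}$ depends only on $b$, and $b$ is determined by $b^q$. So $b^q\mapsto\tilde b^{\,q}$ is a ring homomorphism $B^q\to P/I^{[q]}$. It is the identity on $k=k^q$. The monomials $T^\nu$ with $\nu<q$ are linearly independent over $F^q$, and therefore
\[ B^q[T]\cong B^q[Z_1,\dots,Z_d]/(Z_1^q-T_1^q,\dots,Z_d^q-T_d^q). \]
Sending $Z_i$ to $\tilde T_i$ respects these relations, and defines the required lifting.
\end{proof}

\section{Proof of Theorem 0.1 (\textbf{b}) and (\textbf{c})}

\emph{Proof of} (\textbf{b}). I) Assume first that $V$ is rational. Choose a finite-dimensional subspace $W\subset F$ which contains $1$ and generates the field $F$. Each $W^{(n)}$ has a basis $s_1,s_2,\dots$ with strictly increasing values. Let $A_n\subset V$ be the finite set of the ratios $s_j/s_i$ with $j\geq i$. Every non-zero element of $W^{(n)}$ is the product of some $s_i$ and a unit of $k[A_n]_V$. Every element of $F$ is a quotient of two elements of some $W^{(n)}$. It follows that
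\begin{equation}\label{eq:exhaust}
V=\bigcup_n k[A_n]_V .
\end{equation}

We construct by induction families $f^{(n)}$ of $3d$ elements of $V$ such that $B_n=k[f^{(n)}]_V$ contains $A_n$. The family $f^{(1)}$ is given by (a). Suppose that $f^{(n)}$ has been chosen. By Proposition \ref{prop:T} there are a $p$-basis $T$ in $V$ and a finite set $A'\subset V$ such that the entries of $f^{(n)}$ lie in $k[A']^p[T]$. Using (a), choose $f^{(n+1)}$ so that $B_{n+1}$ contains $A'$, $T$ and $A_{n+1}$. By Lemma \ref{lem:lift} (1),
\[ B_n\subset B_{n+1}^p[T]\subset B_{n+1}. \]

Map $k[X_1,\dots,X_{3d}]$ to $V$ by means of $f^{(n)}$, and let $R_n$ be its localization at the inverse image of $\fm_V$. Then $B_n=R_n/I_n$ for an ideal $I_n$. By Lemma \ref{lem:lift} (2), the inclusion $B_n\subset B_{n+1}$ lifts to
\[ \lambda_n:B_n\longrightarrow R_{n+1}/I_{n+1}^{[p]} .\]
Send each $X_i$ to a lift to $R_{n+1}$ of $\lambda_n(f^{(n)}_i)$. The resulting map $k[X_1,\dots,X_{3d}]\to R_{n+1}$ is compatible with the maps to $V$, so it extends to a local homomorphism $\varphi_n:R_n\to R_{n+1}$. Modulo $I_{n+1}^{[p]}$ it factors through $\lambda_n$. Hence
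\[ \varphi_n(I_n)\subset I_{n+1}^{[p]} .\]
Put $R=\varinjlim R_n$ and $J=\varinjlim I_n$. Then $R/J=V$ by (\ref{eq:exhaust}), and $J\subset J^{[p]}\subset J^2\subset J$.

II) In general write $V=V'_\fp$ with $V'$ rational. Apply I) to $V'$ and localize each $R_n$ at the inverse image of $\fp$. The equalities $J=J^{[p]}=J^2$ are preserved by localization.

III) It remains to prove the homological assertions. The Frobenius of each regular ring $R_n$ is flat, hence so is that of $R$. Thus the map from $R$ to its perfection $R_\perf$ is faithfully flat. The Frobenius automorphism of $R_\perf$ maps $JR_\perf$ onto $J^{[p]}R_\perf=JR_\perf$. So the ring $\widetilde V=V\otimes_RR_\perf$ is perfect. Higher Tor groups of perfect algebras over a perfect ring vanish (\cite{BS} Lemma 3.16). Therefore
\[ \Tor_i^R(V,V)\otimes_RR_\perf=\Tor_i^{R_\perf}(\widetilde V,\widetilde V)=0\qquad(i>0), \]
and $V\otimes^\LL_RV\cong V$. Base change for the cotangent complex along $R\to V$ now gives $\LL_{V/R}\cong\LL_{V/V}=0$. \qed

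\medskip

\emph{Proof of} (\textbf{c}). Choose $q\geq N$. For each valuation ring $V$ of $F$, choose an affine open subset $\Spec D_V$ of $X$ with $D_V\subset V$. Apply Proposition \ref{prop:T} to a finite set of generators of $D_V$. We obtain a $p$-basis $T_V$ and a finite set $A_V\subset V$ containing $T_V$ such that
\[ D_V\subset k[A_V]^q[T_V]. \]
In particular $A_V$ generates the field $F$.

The Zariski--Riemann space of $F/k$ is quasi-compact (\cite{Ma} Theorem 10.5). So there are finitely many of these triples, say $(D_i,T^{(i)},A_i)$ for $i=1,\dots,r$, such that every valuation ring of $F$ contains some $A_i$. Let $W_i$ be the span of $1$ and $A_i$. Let $X'$ be a projective model which dominates $X$ and all the $Y_{W_i}$. By Proposition \ref{prop:albanese} (2) there is a projective birational morphism $Y\to X'$ such that all closed points of $Y$ have embedding dimension at most $2^d-1$. Let $g:Y\to X$ be the composite.

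Let $y\in Y$ be a closed point and put $B=\cO_{Y,y}$. Choose a valuation ring $V$ dominating $B$, and an index $i$ with $A_i\subset V$. The ring $B$ contains the local ring of $Y_{W_i}$ at the center of $V$, which is $k[A_i]_V$. Hence $D_i\subset B^q[T^{(i)}]$. The ring $\cO_{X,g(y)}$ is obtained from $D_i$ by inverting elements which are units of $B$. By Lemma \ref{lem:lift} (1) it is contained in $B^q[T^{(i)}]$. If $B=P/I$, Lemma \ref{lem:lift} (2) lifts $\cO_{X,g(y)}\to B$ to $P/I^{[q]}$. Since $I^{[q]}\subset I^N$, we get a lifting to $P/I^N$. \qed

\begin{thebibliography}{HH95}

\bibitem[Ab]{Ab} S. S. Abhyankar, \emph{Resolution of singularities of embedded algebraic surfaces}, Academic Press, 1966.

\bibitem[Al]{Al} G. Albanese, \emph{Trasformazione birazionale di una superficie algebrica qualunque in un'altra priva di punti multipli}, Rend. Circ. Mat. Palermo 48 (1924), 321--332.

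\bibitem[AD]{AD} B. Antieau and R. Datta, \emph{Valuation rings are derived splinters}, Math. Z. 299 (2021), 827--851.

\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017), 329--423.

\bibitem[CP]{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019), 268--535.

\bibitem[GR]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[HH92]{HH92} M. Hochster and C. Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992), 53--89.

\bibitem[HH95]{HH95} M. Hochster and C. Huneke, \emph{Applications of the existence of big Cohen--Macaulay algebras}, Adv. Math. 113 (1995), 45--117.

\bibitem[HS]{HS} C. Huneke and I. Swanson, \emph{Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Ser. 336, Cambridge Univ. Press, 2006.

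\bibitem[KST]{KST} M. Kerz, F. Strunk and G. Tamme, \emph{Towards Vorst's conjecture in positive characteristic}, Compos. Math. 157 (2021), 1143--1171.

\bibitem[KK]{KK} H. Knaf and F.-V. Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 833--846.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Studies 166, Princeton Univ. Press, 2007.

\bibitem[Li]{Li} J. Lipman, \emph{Relative Lipschitz-saturation}, Amer. J. Math. 97 (1975), 791--813.

\bibitem[Ma]{Ma} H. Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem[PS]{PS} A. Perry and S. Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[PT]{PT} F. Pham and B. Teissier, \emph{Fractions lipschitziennes d'une alg\`ebre analytique complexe et saturation de Zariski}, Centre de Math\'ematiques de l'\'Ecole Polytechnique, 1969.

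\bibitem[Po]{Po} D. Popescu, \emph{Valuation rings as limits of complete intersection rings}, Math. Nachr. 299 (2026), 1517--1535.

\bibitem[Te]{Te} M. Temkin, \emph{Inseparable local uniformization}, J. Algebra 373 (2013), 65--119.

\bibitem[Ti]{Ti} C. Tian, \emph{Resolution of singularities in positive characteristic: Frobenius--Hasse towers and exceptional-history descent}, arXiv:2608.20066.

\bibitem[Za]{Za} O. Zariski, \emph{Local uniformization on algebraic varieties}, Ann. of Math. 41 (1940), 852--896.

\end{thebibliography}

\end{document}
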